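\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{{\bf 1}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\ve}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}

\title[The central path for independent entries]{Polylogarithmic Bounds for the Central Path and the Iteration Count of Linear Programs with Independent Entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study linear programs with $n$ constraints, a random right-hand side and a uniformly random objective direction. The constraint matrix has independent entries with an arbitrary symmetric subgaussian law; random sign matrices are included. We prove that the largest logarithmic derivative of a slack along the central path is bounded, in expectation, by a power of $\log n$, whereas the deterministic bound is $\sqrt n$. As applications, we show that an interior point method follows the path with polylogarithmically many linear systems on average, and that it finds the exact optimum with high probability. The proof uses neither rotational invariance nor a density for the matrix.
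\end{abstract}

\maketitle

\section{Introduction and main results}

Let $A$ be an $n\times d$ matrix with rows $a_1,\dots,a_n$, and consider the linear program
\begin{equation}\label{eq:LP}
\text{maximize } c\cdot y \quad\text{subject to}\quad s_j(y):=b_j-a_j\cdot y\ge0,\quad j=1,\dots,n .
\end{equation}
Interior point methods approach its solution along the central path. This is the curve $y(\mu)$, $\mu>0$, formed by the maximizers of
\[
c\cdot y+\mu\sum_{j=1}^n\log s_j(y).
\]
Each iteration solves a linear system with a matrix $A^TDA$, where $D$ is positive and diagonal, and the basic question is how many such systems are needed. Renegar \cite{R} proved that $O(\sqrt n)$ of them suffice to halve $\mu$. With a weighted barrier, Lee and Sidford \cite{LS} replaced $\sqrt n$ by $\sqrt d$, up to logarithms. There are programs on which following the central path does take many steps \cite{DNT,ABGJ}. In computations, however, the iteration count grows roughly like $\log n$; see \cite{G}. It is an old problem to prove a bound of this kind for random programs.

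The origin of the factor $\sqrt n$ can be read off from the vector
\begin{equation}\label{eq:qdef}
q_j(\mu)=\frac{d\log s_j(y(\mu))}{d\log\mu},\qquad j=1,\dots,n .
\end{equation}
It is the orthogonal projection of $(1,\dots,1)$ onto the range of $\operatorname{diag}(s)^{-1}A$. Its coordinates are therefore at most of order one on average, but a single coordinate may be of order $\sqrt n$. Mizuno, Todd and Ye \cite{MTY} observed that the projection onto a uniformly random subspace has no coordinate larger than $O(\sqrt{\log n})$. From this they obtained ``anticipated'' iteration counts, in which $\sqrt n$ becomes $n^{1/4}$ for their predictor--corrector method and $\log n$ for a long-step method. Their argument is heuristic. The slacks depend on $A$, so the subspace is not uniformly distributed along the path, even if $A$ is Gaussian.

Rigorous probabilistic results have mostly concerned the range of $\mu$ that has to be traversed. For a Gaussian model of Todd \cite{T}, Ye \cite{Y} showed that $O(\sqrt n\log n)$ iterations give an exact solution with high probability. Anstreicher, Ji, Potra and Ye \cite{AJPY} obtained $O(n\log n)$ expected iterations from an infeasible start. Rotationally symmetric constraints were treated in \cite{HB}, and Gaussian perturbations of arbitrary programs in \cite{ST,DST}. Dedieu, Malajovich and Shub \cite{DMS} bounded the total Euclidean curvature of the path, averaged over the signs of the constraints. For matrices with general independent entries, the optimal value was studied in \cite{BOT}. The published average-case iteration bounds known to us all contain a power of the dimension.

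\medskip

In this paper we prove that
\begin{equation}\label{eq:informal}
\E\,\|q(\mu)\|_\infty\le(\log n)^p
\end{equation}
on all scales $\mu$ that are needed to solve the program; see Theorem \ref{t:main}. The entries of $A$ may have any symmetric subgaussian law. In particular they may be random signs, in which case $A$ has no density and its law has no continuous symmetry. As a first application, Theorem \ref{t:follow} shows that the path can be followed with polylogarithmically many linear systems. As a second application, Theorem \ref{t:exact} shows that the last iterate identifies the optimal vertex.

\medskip

To prove \eqref{eq:informal}, we have to separate one row of $A$ from the others. Leave-one-out arguments for convex problems, as in \cite{EK}, delete a row and estimate how far the optimizer moves. For small $\mu$ this motion is highly nonlinear. We keep the point $y$ fixed instead, and let the objective absorb the deleted constraint. A change of variables of Kac--Rice type \cite{AW} then gives the exact joint law of one row and its slack (Proposition \ref{p:law}). Under this law, the positive part of $q_j(1-q_j)$ grows at most linearly in a certain control parameter, while its absolute value grows quadratically. Since $\sum_jq_j(1-q_j)=0$, the control parameter cannot be large.

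Rank-one resolvent identities, combined with the Hanson--Wright inequality, are standard tools for local semicircle laws \cite{ESY}. Cacciapuoti, Maltsev and Schlein \cite{CMS} close such estimates at the level of moments, and they use a bound on a logarithmic derivative to take multiplicative steps in the scale parameter. Both devices appear below, with $\mu$ as the scale parameter. For a resolvent the bound on the logarithmic derivative is deterministic; here it is the main statement to be proved.

\medskip

We now describe the model. Fix $K\ge1$. The entries $a_{jk}$ of $A$ are independent and identically distributed, with
\begin{equation}\label{eq:A}
a_{jk}\overset{\rm law}{=}-a_{jk},\qquad \E\,a_{jk}^2=1,\qquad \E\,e^{a_{jk}^2/K^2}\le2 .
\end{equation}
We set $b_j=(n/d)\beta_j$, where the $\beta_j$ are independent and have a common density $\rho_0$ with
\begin{equation}\label{eq:b}
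K^{-1}\one_{[0,1/K]}\le\rho_0\le K\one_{[0,\infty)},\qquad \E\,\beta_j\le K .
\end{equation}
Examples are the uniform law on $[0,1]$, the exponential law and the half-normal law. Finally $c=\sqrt d\,z$, with $z$ a standard Gaussian vector in $\R^d$, and $A,b,c$ are independent. Multiplying $b$ or $c$ by a positive number only rescales the path and its parameter. The factors $n/d$ and $\sqrt d$ are thus a normalization, and the assumption on $c$ says that its direction is uniform.

Let $P$ be the feasible set of \eqref{eq:LP}. Almost surely it contains the origin in its interior. If $P$ is bounded, the central path exists. Otherwise we put $q(\mu)=0$.

\begin{theorem}\label{t:main}
Assume \eqref{eq:A} and \eqref{eq:b}. There are an absolute constant $p$ and constants $\gamma_0,n_0$, depending only on $K$, with the following property. If
\begin{equation}\label{eq:dim}
n\ge n_0\qquad\text{and}\qquad(\log n)^{100}\le d\le n/\gamma_0,
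\end{equation}
then $P$ is bounded with probability at least $1-n^{-10}$, and
\[
\E\,\max_{1\le j\le n}|q_j(\mu)|\le(\log n)^p
\]
for all $n^{-10}\le\mu\le(\log n)^{-5}$.
\end{theorem}

{\it Remark:} The step count of predictor--corrector methods is governed by the curvature integral of Sonnevend, Stoer and Zhao \cite{SSZ}. Its integrand with respect to $d\mu/\mu$ is $(\sum_jq_j^2(1-q_j)^2)^{1/4}$. By \eqref{eq:ward} below, this is at most $n^{1/4}(1+\|q\|_\infty)^{1/2}$. On the range of Theorem \ref{t:main}, the expected integral is therefore at most $n^{1/4}$ times a power of $\log n$. This is the exponent anticipated in \cite{MTY}.

\medskip

A method with longer steps makes full use of Theorem \ref{t:main}. In Section \ref{s:follow} we define a deterministic barrier method whose accepted iterates are strictly feasible and close to the central path. Each of its inner steps consists of one linear system with a matrix $A^TDA$ and $O(nd)$ further operations in real arithmetic. It does not need a central starting point.

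\begin{theorem}\label{t:follow}
Assume \eqref{eq:A}, \eqref{eq:b} and \eqref{eq:dim}. There is an absolute constant $p'$ such that the expected number of linear systems solved by the method of Section \ref{s:follow} is at most $(\log n)^{p'}$. With probability at least $1-n^{-10}$, the method returns a point $y_{\rm out}$ with
\[
\left|\frac{s_j(y_{\rm out})}{s_j(y(\mu_{\rm out}))}-1\right|\le\frac1{20},\qquad j=1,\dots,n,
\]
for a deterministic $\mu_{\rm out}\le n^{-9}$.
\end{theorem}

One more linear system then gives the exact solution.

\begin{theorem}\label{t:exact}
Assume \eqref{eq:A}, \eqref{eq:b} and \eqref{eq:dim}. With probability at least $1-1/n$, the program \eqref{eq:LP} has a unique optimum, and this optimum is the unique solution of the equations $s_j(y)=0$ for the $d$ indices $j$ with the smallest values of $s_j(y_{\rm out})$.
\end{theorem}

{\it Remark:} We have not tried to optimize the exponents $p$ and $p'$, and the values given by the proof are large. Theorem \ref{t:follow} concerns the method defined below; we make no claim about the step rules of existing solvers.

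\medskip

Section \ref{s:prelim} contains the algebraic identities and the formula for the law of one constraint. Section \ref{s:apriori} gives rough bounds on the slacks. In Section \ref{s:main} we deduce Theorem \ref{t:main} from two-sided estimates for a single constraint, stated in Lemma \ref{l:key} and proved in Section \ref{s:key}. Theorems \ref{t:follow} and \ref{t:exact} are proved in Sections \ref{s:follow} and \ref{s:exact}. The appendix states the concentration inequalities that we use.

\section{Preliminary results}\label{s:prelim}

Throughout the paper
\[
\ell=\log n,\qquad\La=\ell^5,\qquad\delta=d/n .
\]
Constants $C$ depend only on $K$, and $n$ is large in terms of $K$. We write $X\lesssim Y$ if $X\le\ell^kY$ for an absolute constant $k$. An event has \emph{overwhelming probability} if its complement has probability at most $e^{-\ell^2/C}$. This property is preserved under intersections of polynomially many events. The density $\rho$ of $b_j$ satisfies
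\begin{equation}\label{eq:rho}
\rho\le K\delta\ \text{ on }\R,\qquad\rho\ge\delta/K\ \text{ on }[0,\gamma_0/K].
\end{equation}
Until the end of Section \ref{s:key}, we fix $\mu\in[n^{-10},1/\La]$.

\subsection{Identities for the derivative of the path}

Suppose that $P$ is bounded. For $y$ in its interior, with slacks $s_j=s_j(y)$, define
\[
H=\sum_j\frac{a_ja_j^T}{s_j^2},\quad G=H^{-1},\quad u=G\sum_j\frac{a_j}{s_j},\quad q_j=\frac{a_j\cdot u}{s_j},\quad\la_j=\frac{a_j^TGa_j}{s_j^2}.
\]
The central point is characterized by
\begin{equation}\label{eq:central}
c=\mu\sum_j\frac{a_j}{s_j}.
\end{equation}
Differentiation gives $\mu\,dy/d\mu=-u$. Hence, at $y=y(\mu)$, the numbers $q_j$ agree with \eqref{eq:qdef}.

The matrix with entries $a_j^TGa_k/(s_js_k)$ is an orthogonal projection of rank $d$. It has diagonal $(\la_j)$ and maps $(1,\dots,1)$ to $q$. Together with $\Tr G^2H=\Tr G$, this gives
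\begin{equation}\label{eq:sums}
\sum_jq_j^2=\sum_jq_j\le n,\qquad 0\le\la_j\le1,\qquad\sum_j\la_j=d,\qquad\sum_j\frac{|Ga_j|^2}{s_j^2}=\Tr G .
\end{equation}
Put $D_j=\min(|q_j|,|1-q_j|)$. The numbers $q_j(1-q_j)$ sum to zero, and each is at most $\min(1/4,D_j)$. Therefore
\begin{equation}\label{eq:ward}
\sum_j|q_j(1-q_j)|\le\min\Big(\frac n2,\ 2\sum_jD_j\Big).
\end{equation}

Our estimates are expressed through the control parameters
\[
V=\Tr G,\qquad W=1+\frac{|u|}{\sqrt V},\qquad r=\frac{V^2}{\Tr G^2},\qquad N=1+\sum_j\la_j(1-\la_j),
\]
and through the weight
\[
m=\frac1N+\frac1r .
\]
Since $r,N\ge1$, we have $m\le2$. Moreover $|u|^2\le V\,u^THu=V\sum_jq_j^2$, so that $W\le1+\sqrt n$.

\subsection{Removal of one constraint}

Fix an index $i$. Let $P_i$ be the polyhedron defined by the constraints $j\ne i$, and suppose that it is bounded. An \emph{environment} is a collection
\[
\omega=\big((a_j,b_j)_{j\ne i},\,y\big),\qquad y\in\operatorname{int}P_i .
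\]
A prime marks a quantity formed at the same point $y$ from the constraints $j\ne i$ alone. Thus $G',u',V',W',r',N',m'$ are functions of $\omega$, and so is
\[
c'=\mu\sum_{j\ne i}\frac{a_j}{s_j}.
\]
The unprimed quantities are functions of $(\omega,a,s)$, where $a=a_i$ and $s=s_i>0$. We set
\[
\kappa=a^TG'a,\qquad\xi=a\cdot u' .
\]

\begin{lemma}\label{l:alg}
We have $\det H=(1+\kappa/s^2)\det H'$ and
\begin{gather}
G=G'-\frac{G'aa^TG'}{s^2+\kappa},\qquad u=u'+\frac{s-\xi}{s^2+\kappa}\,G'a,\label{eq:rank1}\\
\la_i=\frac{\kappa}{s^2+\kappa},\qquad q_i=\frac{\kappa+s\xi}{s^2+\kappa},\qquad\frac{|Ga|^2}{s^2}=\frac{s^2|G'a|^2}{(s^2+\kappa)^2}.\label{eq:qi}
\end{gather}
Furthermore,
\begin{equation}\label{eq:compare}
(1+\kappa/s^2)^{-1}G'\preceq G\preceq G',\qquad N/3\le N'\le3N .
\end{equation}
\end{lemma}

\begin{proof}
The identities follow from $H=H'+aa^T/s^2$ and the Sherman--Morrison formula. The matrix inequalities follow from $0\preceq aa^T\preceq\kappa H'$. For $j\ne i$ we have $\la_j\le\la_j'$, and $\sum_{j\ne i}(\la_j'-\la_j)=\la_i\le1$ by \eqref{eq:sums}. The function $t(1-t)$ is $1$-Lipschitz on $[0,1]$. Hence $|N-N'|\le5/4$, which suffices because $N,N'\ge1$.
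\end{proof}

\subsection{The law of one constraint}

The map $y\mapsto c'$ is the gradient of a convex function which has a positive definite Hessian and diverges at the boundary of the bounded set $P_i$. It is therefore a diffeomorphism from $\operatorname{int}P_i$ onto $\R^d$. We denote its inverse by $Y_i$. Thus $Y_i(c)$ is the central point of the program without constraint $i$.

There are two natural random environments. We write $\omega_i$ for the one with $y=y(\mu)$. We write $\E'$ for the expectation over the one with $y=Y_i(c)$, restricted to the event that $P_i$ is bounded. Let $\E_a$ denote the expectation over an independent row $a$, and let $\psi$ be the density of $c$. Define
\[
\Phi_\tau(a)=\frac{\psi(c'+\tau a)}{\psi(c')}=\exp\Big(-\frac{\tau\,a\cdot c'}{d}-\frac{\tau^2|a|^2}{2d}\Big).
\]
To each environment we attach the measure $\nu_\omega$ on pairs $(a,s)$ given by
\[
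\int F\,d\nu_\omega=\E_a\int_0^\infty F(a,s)\,\rho(s+a\cdot y)\Big(1+\frac{\kappa}{s^2}\Big)\Phi_{\mu/s}(a)\,ds .
\]

\begin{proposition}\label{p:law}
For every measurable $F\ge0$,
\[
\E\big[\one(P_i\text{ is bounded})\,F\big(\omega_i,a_i,s_i(y(\mu))\big)\big]=\E'\int F(\omega,a,s)\,d\nu_\omega .
\]
\end{proposition}

\begin{proof}
Fix $A$ and $(b_j)_{j\ne i}$ with $P_i$ bounded. For each $b_i>0$, equation \eqref{eq:central} defines a diffeomorphism $y\mapsto c$ from $\operatorname{int}P$ onto $\R^d$, with Jacobian $\mu^d\det H$. The expectation over $b_i$ and $c$ is therefore
\[
\int db_i\,\rho(b_i)\int_{\operatorname{int}P}F\;\psi(c'+\mu a/s)\,\mu^d\det H\,dy .
\]
Exchange the integrals and substitute $b_i=s+a\cdot y$. The domain becomes $y\in\operatorname{int}P_i$, $s>0$. By Lemma \ref{l:alg}, we obtain
\[
\int_{\operatorname{int}P_i}\psi(c')\,\mu^d\det H'\int_0^\infty F\;\rho(s+a\cdot y)\Big(1+\frac\kappa{s^2}\Big)\Phi_{\mu/s}(a)\,ds\,dy .
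\]
Here $\psi(c')\mu^d\det H'\,dy$ is the law of $Y_i(c)$. Averaging over the remaining variables finishes the proof.
\end{proof}

\section{A priori bounds on the slacks}\label{s:apriori}

\subsection{Geometry of the feasible set}

We call a vector $c'=\sqrt d\,z'$ \emph{flat} if
\[
\|z'\|_\infty\le2\ell\qquad\text{and}\qquad\big||z'|^2-d\big|\le2\ell\sqrt d .
\]
A flat vector satisfies $|c'|^2\le2d^2$.

\begin{lemma}\label{l:geom}
There is a constant $R=R(K)$ such that, if $\gamma_0\ge KR$, the following statements hold with overwhelming probability, for all $i$ and all $\tau\in[0,\La]$.
\begin{itemize}
\item[i)] $P_i$ lies in the ball $B_R$ of radius $R$ about the origin, and
\[
\sum_{j\ne i:\ b_j\le R}a_ja_j^T\succeq \frac d4\,I .
\]
\item[ii)] $|a_i|^2\le2d$ and $e^{-\ell^2}\le b_i\le e^{\ell^2}$. Moreover,
\[
\sum_j\frac1{1+b_j}\le Cd\ell,\qquad\Big|\sum_j\frac{a_j}{1+b_j}\Big|\le d\ell^2 .
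\]
\item[iii)] The vector $c-\tau a_i$ is flat.
\item[iv)] $(c-\tau a_i)\cdot Y_i(c-\tau a_i)\ge d/\ell^2$.
\end{itemize}
\end{lemma}

\begin{proof}
i) Let $J=\{j:b_j\le R/2\}$. By \eqref{eq:rho} and Chernoff's bound, $|J|\ge Rd/(4K)$ with overwhelming probability. Condition on $b$. By \eqref{eq:PZ} and symmetry, $\P(a\cdot v\ge1/2)\ge p_0/2$ for each unit vector $v$. By Proposition \ref{p:VC}, with overwhelming probability all unit vectors $v$ satisfy
\[
\big|\{j\in J:a_j\cdot v\ge1/2\}\big|\ge\frac{3p_0}8|J|-C\sqrt{d|J|}\ge2d,
\]
provided $R$ is large. At least $d$ of these indices differ from $i$. This implies both claims.

\medskip

ii) The bound on $|a_i|$ follows from \eqref{eq:HW}, and the bounds on $b_i$ from \eqref{eq:b}. Next,
\[
\E\,(1+b_j)^{-1}\le K\delta\log(1+n)+1/n,
\]
so Chernoff's bound controls the first sum. Given $b$, \eqref{eq:hoef} shows that with overwhelming probability each coordinate of the second sum is at most $\ell\,(Cd\ell)^{1/2}$ in absolute value.

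\medskip

iii) With overwhelming probability we have $\|z\|_\infty\le\ell$, $||z|^2-d|\le\ell\sqrt d$, $\|a_i\|_\infty\le\ell$ and $|a_i\cdot z|\le2\ell\sqrt d$. Subtracting $\tau a_i/\sqrt d$ from $z$ then changes each coordinate by at most $\ell$. It changes $|z|^2$ by at most $4\La\ell+2\La^2\le\ell\sqrt d$.

\medskip

iv) We construct a comparison point. Let $J_0=\{j:b_j\le1/(4K)\}$. With overwhelming probability $|J_0|\le d/2$. Let $v$ be the normalized projection of $c$ onto the orthogonal complement of the rows indexed by $J_0$. Given $b$, the other rows are independent of $v$. With overwhelming probability, therefore, $c\cdot v\ge d/2$ and $|a_j\cdot v|\le\ell$ for all $j$. The point $\hat y=v/(8K\ell)$ then satisfies
\[
|a_j\cdot\hat y|\le1,\qquad s_j(\hat y)\ge b_j/2,\qquad(c-\tau a_i)\cdot\hat y\ge\frac{d}{16K\ell}-\La .
\]

Set $B(y)=\sum_{j\ne i}\log\big(s_j(y)/(1+b_j)\big)$. If $b_j\ge3$, the $j$-th term of $B(\hat y)$ is at least $-4/(1+b_j)$. If $b_j<3$, it is at least $-2\ell^2\ge-8\ell^2/(1+b_j)$. Hence $B(\hat y)\ge-Cd\ell^3$ by ii). On the other hand, $\log t\le t-1$ gives, for every $y\in\operatorname{int}P_i$,
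\[
B(y)\le-\sum_{j\ne i}\frac{a_j\cdot y}{1+b_j}\le2Rd\ell^2 .
\]
The point $Y_i(c-\tau a_i)$ maximizes $(c-\tau a_i)\cdot y+\mu B(y)$. Comparing it with $\hat y$, we find
\[
(c-\tau a_i)\cdot Y_i(c-\tau a_i)\ge\frac d{16K\ell}-\La-C\mu d\ell^3\ge\frac d{\ell^2},
\]
because $\mu\le\ell^{-5}$.
\end{proof}

\subsection{The tilted law of a row}

The next lemma says that the factor $\Phi_\tau$ has bounded mass, and that its main effect is to shift the row by $-\tau c'/d$.

\begin{lemma}\label{l:tilt}
Let $c'$ be flat, $0\le\tau\le\La$ and $|y|\le R$. Then $\E_a\Phi_\tau\le2$, and
\[
\E_a\big[\Phi_\tau\,\one\big(|a\cdot y+\tau\,c'\cdot y/d|\ge\ell\big)\big]\le e^{-\ell^2/C}.
\]
\end{lemma}

\begin{proof}
In this proof, $\alpha_1,\dots,\alpha_d$ denote the coordinates of $a$. Put $z'=c'/\sqrt d$, $\ve=\tau/\sqrt d$ and $\eta=2\La\ell/\sqrt d$. Then $\Phi_\tau=\prod_ke^{t_k}$, where
\[
t_k=-\ve z_k'\alpha_k-\ve^2\alpha_k^2/2,\qquad|t_k|\le\eta\,(|\alpha_k|+\alpha_k^2).
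\]
By \eqref{eq:dim}, the numbers $\eta$, $\eta^2\sqrt d$ and $\eta^3d$ tend to zero. Taylor's formula and \eqref{eq:A} give
\[
\E\,e^{t_k}=1+\frac{\ve^2}2(z_k'^2-1)+O(\eta^3),\qquad\E\,\alpha_ke^{t_k}=-\ve z_k'+O(\eta^2).
\]
Consequently $\E_a\Phi_\tau\le\exp(\ve^2\ell\sqrt d+C\eta^3d)\le2$.

Under the probability measure with density $\Phi_\tau/\E_a\Phi_\tau$, the coordinates are still independent. Their means are $-\ve z_k'+O(\eta^2)$. By Cauchy--Schwarz, the expectation of $e^{\alpha_k^2/(2K^2)}$ under this measure is at most $C$, so they are uniformly subgaussian. The mean of $a\cdot y$ is $-\tau c'\cdot y/d+O(\eta^2\sqrt d)$. Now apply \eqref{eq:hoef} to the centered coordinates.
\end{proof}

\subsection{Upper and lower bounds on the slacks}

\begin{proposition}\label{p:slack}
With overwhelming probability, the slacks at $y(\mu)$ satisfy
\begin{equation}\label{eq:slack}
s_i\ge\frac\mu\La\qquad\text{and}\qquad\frac{\mu}{\La^2}\le\frac{s_i}{1+b_i}\le\La^2\qquad\text{for all }i .
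\end{equation}
\end{proposition}

\begin{proof}
Fix $i$ and define
\[
h(\tau)=a_i\cdot Y_i(c-\tau a_i),\qquad\chi(\tau)=(c-\tau a_i)\cdot Y_i(c-\tau a_i)/d .
\]
The map $Y_i$ is the inverse of the gradient of a convex function. It is thus monotone, and $h$ is nonincreasing. By \eqref{eq:central}, $y(\mu)=Y_i(c-x a_i)$ with $x=\mu/s_i$. Hence $h(x)=b_i-s_i$.

Fix $\tau\in\{0,\La\}$. Consider the event that $P_i\subset B_R$, that $c-\tau a_i$ is flat, and that $|h(\tau)+\tau\chi(\tau)|\ge\ell$. In the integral for its probability, substitute $c'=c-\tau a_i$. This produces the factor $\Phi_\tau(a_i)$, and the point $Y_i(c')$ no longer depends on $a_i$. By Lemma \ref{l:tilt}, the probability is at most $e^{-\ell^2/C}$.

Lemma \ref{l:geom} gives $\ell^{-2}\le\chi(\La)\le2R$. Thus, with overwhelming probability,
\[
h(0)\le\ell\qquad\text{and}\qquad-3R\La\le h(\La)\le-\ell^3+\ell<-1 .
\]
If $x\ge\La$, we would have $h(\La)\ge h(x)\ge-s_i\ge-1$. So $x<\La$, which is the first claim. It follows that $h(\La)\le b_i-s_i\le h(0)$, and therefore
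\[
\max(\mu/\La,\ b_i-\ell)\le s_i\le b_i+3R\La .
\]
This implies the second claim; for its lower bound, distinguish the cases $b_i\ge2\ell+1$ and $b_i<2\ell+1$.
\end{proof}

\section{Bound on the logarithmic derivative; proof of Theorem \ref{t:main}}\label{s:main}

We call an environment \emph{regular} if
\[
P_i\subset B_R,\qquad c'\text{ is flat},\qquad\mu^2\La^{-5}\le V'\le\La^5 .
\]
For such an environment, let $\theta$ be the point of $[\mu,1]$ closest to $\sqrt{V'}$. Then
\begin{equation}\label{eq:theta}
\La^{-5}\le\theta^2/V'\le\La^5 .
\end{equation}
We call an environment \emph{wide} if $r'\ge\La^{10}$, and \emph{narrow} otherwise. A row $a$ is \emph{typical} for $\omega$ if
\begin{equation}\label{eq:typ}
|\xi|\le\La^2|u'|,\qquad\kappa\le\La^4V',\qquad|G'a|^2\le\La^4\Tr G'^2,
\end{equation}
and if, in case $\omega$ is wide, also $\kappa\ge V'/2$. Let $T_\omega$ be the set of typical rows, and let $\mathcal I=[\mu/\La,e^{2\ell^2}]$.

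From now on, random unprimed quantities are evaluated at $y(\mu)$. We write $V_i',W_i',m_i'$, and so on, for the primed quantities of $\omega_i$.

\begin{lemma}\label{l:omega}
Let $\Omega$ be the event that, for every $i$, the environment $\omega_i$ is regular and $(a_i,s_i)\in T_{\omega_i}\times\mathcal I$. Then $\Omega$ has overwhelming probability.
\end{lemma}

\begin{proof}
Suppose that the conclusions of Lemma \ref{l:geom} and Proposition \ref{p:slack} hold. Then $s_i\in\mathcal I$, and $c'=c-(\mu/s_i)a_i$ is flat. Moreover,
\[
H_i'\succeq\frac{d}{C\La^4}\,I,\qquad\Tr H_i'\le\frac{2d\La^4}{\mu^2}\sum_j\frac1{(1+b_j)^2}\le\frac{Cd^2\ell\La^4}{\mu^2}.
\]
The first bound gives $V_i'\le\La^5$. The second gives $V_i'\ge d^2/\Tr H_i'\ge\mu^2\La^{-5}$. Hence $\omega_i$ is regular.

By Proposition \ref{p:law}, it remains to bound $\nu_\omega(T_\omega^c\times\mathcal I)$ for regular $\omega$. Apply \eqref{eq:HW} to $u'u'^T$, $G'$ and $G'^2$, and note that $V'/\|G'\|\ge\sqrt{r'}$. This gives $\P(a\notin T_\omega)\le e^{-\La^4/C}$. By Proposition \ref{p:HW} we also have $\E_a(1+\kappa)^2\le C\La^{10}$, and $\E_a\Phi_\tau^4\le e^{C\La^2}$ for $\tau\le\La$. H\"older's inequality yields
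\[
\nu_\omega(T_\omega^c\times\mathcal I)\le Ke^{2\ell^2}\frac{\La^2}{\mu^2}\sup_{0\le\tau\le\La}\E_a\big[(1+\kappa)\Phi_\tau\one(a\notin T_\omega)\big]\le e^{-\La^3}.\qedhere
\]
\end{proof}

On $\Omega$, the control parameters of the full program can be compared with those of the environments.

\begin{lemma}\label{l:stable}
On $\Omega$ we have $m\lesssim m_i'$ for every $i$. If $\omega_i$ is wide, then also
\[
W_i'/2\le W\le2W_i'\qquad\text{and}\qquad D_i\le\La^2W_i' .
\]
\end{lemma}

\begin{proof}
We drop the index from the primed quantities. By \eqref{eq:compare}, $1/N\le3/N'$. If $\omega_i$ is narrow, then $1/r\le1\le\La^{10}/r'$.

If $\omega_i$ is wide, then $|G'a|\le\La^2V'/\sqrt{r'}\le V'/\La^3$ and $\kappa\ge V'/2$. From \eqref{eq:rank1} we get $V'/2\le V\le V'$ and
\[
|u-u'|\le|G'a|\Big(\frac1{2\sqrt\kappa}+\frac{|\xi|}{\kappa}\Big)\le\frac{\sqrt{V'}+|u'|}{4}.
\]
These bounds give the comparison of $W$ and $W'$. Since $\Tr G^2\le\Tr G'^2$, we also have $r\ge r'/4$. Finally, \eqref{eq:qi} gives $D_i\le|q_i|\le1+|\xi|/(2\sqrt\kappa)\le\La^2W'$.
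\end{proof}

The main estimate is the following. In it, the unprimed quantities are regarded as functions of $(\omega,a,s)$.

\begin{lemma}\label{l:key}
Let $\gamma_0$ be large in terms of $K$, and let $\omega$ be regular.
\begin{itemize}
\item[i)] We have the upper bounds
\begin{equation}\label{eq:up}
\int_{T_\omega\times\mathcal I}\la_i(1-\la_i)\,d\nu_\omega\lesssim\delta\theta,\qquad\int_{T_\omega\times\mathcal I}D_i\,d\nu_\omega\lesssim\delta\theta\,W' .
\end{equation}
\item[ii)] We have the lower bounds
\begin{align}
\delta\theta\,m'&\lesssim\int\Big(\frac{\la_i(1-\la_i)}{N}+\frac{|Ga|^2}{s^2V}\Big)d\nu_\omega,\label{eq:low0}\\
\delta\theta\,m'W'^2&\lesssim\delta\theta\,m'+\int m\,|q_i(1-q_i)|\,d\nu_\omega .\label{eq:low2}
\end{align}
\end{itemize}
\end{lemma}

The same factor $\delta\theta$ occurs in all four estimates, so we never need to know its size. We postpone the proof of the lemma to Section \ref{s:key}.

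\begin{proof}[Proof of Theorem \ref{t:main}]
The boundedness of $P$ is contained in Lemma \ref{l:geom}. For $k=0,1,2$, define
\[
S_k=\sum_{i=1}^n\E'\big[\one(\omega\text{ is regular})\,\delta\theta\,m'W'^k\big].
\]
These numbers are finite. We first show that they are $\lesssim1$.

Sum \eqref{eq:low0} over $i$ and apply Proposition \ref{p:law}. The definition of $N$ and the last identity in \eqref{eq:sums} give
\begin{equation}\label{eq:S0}
S_0\lesssim\E\Big[\one(P\text{ is bounded})\sum_i\Big(\frac{\la_i(1-\la_i)}N+\frac{|Ga_i|^2}{s_i^2V}\Big)\Big]\le2 .
\end{equation}
In the same way, \eqref{eq:up} gives
\begin{equation}\label{eq:S1}
\E\,\one_\Omega\sum_im_i'W_i'\la_i(1-\la_i)\lesssim S_1,\qquad\E\,\one_\Omega\sum_im_i'W_i'^kD_i\lesssim S_{k+1}\quad(k=0,1).
\end{equation}
Next we sum \eqref{eq:low2}. The weight $m$ does not depend on $i$, so we can apply \eqref{eq:ward}. Together with Lemmas \ref{l:omega} and \ref{l:stable}, this yields
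\[
\begin{split}
S_2&\lesssim S_0+\E\Big[\one(P\text{ is bounded})\,m\sum_i|q_i(1-q_i)|\Big]\\
&\lesssim S_0+n\,\P(\Omega^c)+\E\,\one_\Omega\sum_im_i'D_i\ \lesssim\ 1+S_1 .
\end{split}
\]
By Cauchy--Schwarz and \eqref{eq:S0}, $S_1\le\sqrt{S_0S_2}\lesssim\sqrt{S_2}$. We conclude that
\begin{equation}\label{eq:S2}
S_1\le S_2\lesssim1 .
\end{equation}

\medskip

It remains to pass from these weighted sums to the maximum. On $\Omega$, call an index wide or narrow according to its environment. For narrow indices we have $1\le\La^{10}m_i'$. Hence \eqref{eq:S1} and \eqref{eq:S2} imply
\begin{equation}\label{eq:narrow}
\E\,\one_\Omega\sum_{i\text{ narrow}}\big(D_i+\la_i(1-\la_i)\big)\lesssim1 .
\end{equation}

Let $D_*$ be the maximum of $D_i$ over the wide indices, with $D_*=0$ if there are none. Write $N=N_1+N_2$, where
\[
N_1=\sum_{i\text{ wide}}\la_i(1-\la_i),\qquad N_2=1+\sum_{i\text{ narrow}}\la_i(1-\la_i).
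\]
Since $N_2/N\le\sqrt{N_2/N}$, we have
\begin{equation}\label{eq:split}
D_*=\frac{D_*N_1}N+\frac{D_*N_2}N\le\frac{D_*N_1}{N}+\frac{D_*^2}N+N_2 .
\end{equation}
By Lemma \ref{l:stable}, $D_*\lesssim W\le2W_i'$ for every wide $i$. Using also $1/N\le3m_i'$, we obtain
\[
\frac{D_*N_1}N\lesssim\sum_im_i'W_i'\la_i(1-\la_i),\qquad\frac{D_*^2}N\le\sum_{i\text{ wide}}\frac{D_i^2}N\lesssim\sum_im_i'W_i'D_i .
\]
By \eqref{eq:S1}, \eqref{eq:S2} and \eqref{eq:narrow}, each term on the right of \eqref{eq:split} has expectation $\lesssim1$ on $\Omega$. Combining this with \eqref{eq:narrow}, we get $\E\,\one_\Omega\max_iD_i\lesssim1$.

Finally $|q_i|\le1+D_i$, and the complement of $\Omega$ contributes at most $\sqrt n\,\P(\Omega^c)\le1$. Hence $\E\|q(\mu)\|_\infty\lesssim1$. All estimates were uniform in $\mu\in[n^{-10},1/\La]$.
\end{proof}

\section{Proof of Lemma \ref{l:key}}\label{s:key}

\subsection{Proof of the upper bounds}

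The factor $1+\kappa/s^2$ in $\nu_\omega$ cancels a denominator in \eqref{eq:qi}. Indeed,
\[
\Big(1+\frac\kappa{s^2}\Big)q_i=\frac{\kappa}{s^2}+\frac\xi s,\qquad\Big(1+\frac\kappa{s^2}\Big)(1-q_i)=1-\frac\xi s,\qquad\Big(1+\frac\kappa{s^2}\Big)\la_i(1-\la_i)=\frac{\kappa}{s^2+\kappa}.
\]
Put $g(s)=\min(1,\La^4V'/s^2)$. For a typical row, \eqref{eq:typ} gives
\[
\Big(1+\frac\kappa{s^2}\Big)\la_i(1-\la_i)\le g(s),\qquad\Big(1+\frac\kappa{s^2}\Big)D_i\le g(s)+\frac{\La^2|u'|}{s}.
\]
The right-hand sides do not depend on $a$. For $s\in\mathcal I$ we have $\mu/s\le\La$. Lemma \ref{l:tilt} and \eqref{eq:rho} therefore give
\[
\E_a\big[\rho(s+a\cdot y)\,\Phi_{\mu/s}(a)\big]\le2K\delta .
\]
Moreover $\int_0^\infty g(s)\,ds=2\La^2\sqrt{V'}$ and $\int_{\mathcal I}ds/s\le3\ell^2$. Since $|u'|\le W'\sqrt{V'}$, both bounds in \eqref{eq:up} follow from \eqref{eq:theta}.

\subsection{Proof of the lower bounds}

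Let $M$ be a positive semidefinite matrix depending only on $\omega$. For a constant $C_1$, consider the rows satisfying
\begin{equation}\label{eq:test}
\begin{gathered}
a^TMa\ge\tfrac12\Tr M,\\
|a|^2\le C_1^2d,\qquad|a\cdot c'|\le C_1d,\qquad|a\cdot y|\le C_1,\qquad\kappa\le C_1^2V' .
\end{gathered}
\end{equation}
By \eqref{eq:PZ}, the first condition holds with probability at least $p_0$. By Markov's inequality, the other four fail with total probability at most $(4+R^2)/C_1^2$. We fix $C_1=C_1(K)$ so that this is at most $p_0/2$. All five conditions are invariant under $a\mapsto-a$. With probability at least $p_0/4$, therefore, they hold together with $a\cdot y\ge0$.

Let $\Theta_M$ be the set of pairs $(a,s)$ with such a row $a$ and with $\theta\le s\le2\theta$. On this set $\mu/s\le1$, and hence $\Phi_{\mu/s}\ge e^{-C_1-C_1^2/2}$. Also $0\le s+a\cdot y\le2+C_1$. If $\gamma_0\ge K(2+C_1)$, then \eqref{eq:rho} gives
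\begin{equation}\label{eq:mass}
\nu_\omega(\Theta_M)\ge\delta\theta/C .
\end{equation}
By \eqref{eq:theta} and \eqref{eq:test}, on $\Theta_M$ we also have
\begin{equation}\label{eq:scale}
V'\lesssim s^2\le s^2+\kappa\lesssim V' .
\end{equation}

We now make three choices of $M$. For $M=G'$, equations \eqref{eq:qi}, \eqref{eq:compare} and \eqref{eq:scale} show that on $\Theta_M$
\[
\frac{\la_i(1-\la_i)}N=\frac{s^2\kappa}{N(s^2+\kappa)^2}\gtrsim\frac1{N'} .
\]
For $M=G'^2$, using $V\le V'$, we find on $\Theta_M$
\[
\frac{|Ga|^2}{s^2V}=\frac{s^2|G'a|^2}{V(s^2+\kappa)^2}\gtrsim\frac{\Tr G'^2}{V'^2}=\frac1{r'} .
\]
Together with \eqref{eq:mass}, these two bounds prove \eqref{eq:low0}.

Finally, take $M=u'u'^T$. On $\Theta_M$ we have
\[
|q_i-\la_i|=\frac{s|\xi|}{s^2+\kappa}\gtrsim\frac{|u'|}{\sqrt{V'}}=W'-1 .
\]
Since $0\le\la_i\le1$, and $t^2\le4+2|t(1-t)|$ for all real $t$, it follows that $W'^2\lesssim1+|q_i(1-q_i)|$. By \eqref{eq:compare} and \eqref{eq:scale}, $\Tr G'^2\lesssim\Tr G^2$ on $\Theta_M$. Since $V\le V'$ and $N\le3N'$, this gives $m'\lesssim m$. Thus
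\[
m'W'^2\lesssim m'+m\,|q_i(1-q_i)|\qquad\text{on }\Theta_M .
\]
We average this inequality over $\Theta_M$ with respect to $\nu_\omega$, multiply by $\delta\theta$ and use \eqref{eq:mass}. This proves \eqref{eq:low2}.\qed

\section{Following the central path}\label{s:follow}

In this section we define the method and prove Theorem \ref{t:follow}. The centering routine replaces the logarithm by a quadratic function outside a fixed range of relative slacks. Extensions of this kind have been used to take long steps in flow problems \cite{KLS,AMV}.

\subsection{The centering routine}

For $\Gamma\ge9$, let $f_\Gamma$ be the $C^2$ function on $\R$ which equals $-\log t$ on $[1/\Gamma,\Gamma]$ and is quadratic on each of the two remaining half-lines. Then $\Gamma^{-2}\le f_\Gamma''\le\Gamma^2$.

The routine receives $\Gamma$, a parameter $\mu$, positive reference slacks $\sigma_1,\dots,\sigma_n$ and a starting point. Put
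\[
F(y)=-\frac{c\cdot y}\mu+\sum_jf_\Gamma\Big(\frac{s_j(y)}{\sigma_j}\Big),\qquad M=\sum_j\frac{a_ja_j^T}{\sigma_j^2},\qquad\|v\|_*^2=v^TM^{-1}v .
\]
If $M$ is singular, the routine rejects. Otherwise it performs $\lceil\Gamma^4\ell\rceil$ steps
\[
y\ \leftarrow\ y-\Gamma^{-2}M^{-1}\nabla F(y).
\]
It \emph{accepts} the last point if $\|\nabla F(y)\|_*\le1/(20\Gamma^3)$ and $2/\Gamma\le s_j(y)/\sigma_j\le\Gamma/2$ for all $j$. Otherwise it rejects.

\begin{lemma}\label{l:center}
Suppose that $P$ is bounded and that $20\Gamma^6\le\sqrt n$.
\begin{itemize}
\item[i)] If the routine accepts $y$, then $|s_j(y)/s_j(y(\mu))-1|\le1/20$ for all $j$.
\item[ii)] The routine accepts if, for all $j$, the starting point satisfies $0\le s_j/\sigma_j\le\Gamma$ and the central point satisfies $3/\Gamma\le s_j(y(\mu))/\sigma_j\le\Gamma/3$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $\Gamma^{-2}M\preceq\nabla^2F\preceq\Gamma^2M$ on all of $\R^d$. Hence $F$ has a unique minimizer $\bar y$, and each step reduces $\|\nabla F\|_*$ at least by the factor $1-\Gamma^{-4}$. The same bounds give
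\begin{equation}\label{eq:dist}
\Gamma^{-2}\|\nabla F(y)\|_*\le\Big(\sum_j\frac{(s_j(y)-s_j(\bar y))^2}{\sigma_j^2}\Big)^{1/2}\le\Gamma^2\|\nabla F(y)\|_* .
\end{equation}

If $y$ is accepted, then $|s_j(y)-s_j(\bar y)|\le\sigma_j/(20\Gamma)$. All ratios $s_j(\bar y)/\sigma_j$ therefore lie in $(1/\Gamma,\Gamma)$. The equation $\nabla F(\bar y)=0$ then coincides with \eqref{eq:central}. So $\bar y=y(\mu)$, and i) follows.

Under the assumptions of ii), $\nabla F(y(\mu))=0$, so again $\bar y=y(\mu)$. By \eqref{eq:dist}, the initial value of $\|\nabla F\|_*$ is at most $\Gamma^3\sqrt n$. Its final value is at most $\Gamma^3/\sqrt n\le1/(20\Gamma^3)$. The condition on the slacks then follows from \eqref{eq:dist}.
\end{proof}

\subsection{The method and its iteration count}

Put
\[
\mu_t=e^{-t}/\La,\qquad T=\lceil9\ell\rceil,\qquad\Delta=1/\lceil2\sqrt n\rceil .
\]
Then $\mu_{\rm out}:=\mu_T$ lies in $[n^{-10},n^{-9}]$. The method uses only values of $t$ in the grid $\Delta\mathbb Z\cap[0,T]$.

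\medskip

{\it Initial stage.} Call the routine with $\mu=\mu_0$, $\Gamma=3\La^3$ and $\sigma_j=1+b_j$, starting from the origin. If it rejects, stop with failure. Otherwise set $t=0$ and keep the accepted point $y$.

\medskip

{\it Subsequent stages.} Given $(t,y)$ with $t<T$, set $\sigma_j=s_j(y)$ and $\Gamma=9$. To \emph{test} a grid point $t'>t$ means to call the routine with $\mu=\mu_{t'}$, starting from $y$.
\begin{enumerate}
\item Test $T$. If the routine accepts, return the accepted point as $y_{\rm out}$.
\item Otherwise test $t+\Delta$. If the routine rejects, stop with failure.
\item Otherwise use bisection to find a grid point $t'\ge t+\Delta$ such that $t'$ is accepted and $t'+\Delta$ is rejected. Continue from $t'$ and its accepted point.
\end{enumerate}
The bisection maintains an accepted left endpoint and a rejected right endpoint, so it requires no monotonicity. All linear systems within one stage have the same matrix.

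\begin{proof}[Proof of Theorem \ref{t:follow}]
The initial stage solves $O(\La^{12}\ell)$ systems. By Proposition \ref{p:slack} with $\mu=1/\La$ and by Lemma \ref{l:center}, it accepts with overwhelming probability. Every later stage makes $O(\ell)$ tests, and thus solves $O(\ell^2)$ systems. There are never more than $T/\Delta\le n$ such stages. The event that $P$ is unbounded therefore contributes at most $1$ to their expected number.

Suppose that $P$ is bounded and that the initial stage accepts. Define
\[
\mathcal L(t,t')=\int_t^{t'}\|q(\mu_\tau)\|_\infty\,d\tau .
\]
By \eqref{eq:qdef}, each slack changes by a factor between $e^{-\mathcal L(t,t')}$ and $e^{\mathcal L(t,t')}$ along this part of the path. If $\mathcal L(t,t')\le1$, part i) of Lemma \ref{l:center} gives
\[
\frac13\le\frac1{1.05\,e}\le\frac{s_j(y(\mu_{t'}))}{\sigma_j}\le\frac{e}{0.95}\le3 .
\]
By part ii), the point $t'$ is then accepted.

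Since $\|q\|_\infty\le\sqrt n$, every grid interval has $\mathcal L\le1/2$. Thus the method never fails in step (2). In step (3), the rejection of $t'+\Delta$ implies $\mathcal L(t,t'+\Delta)>1$, and hence $\mathcal L(t,t')>1/2$. The number of stages after the initial one is therefore at most $1+2\mathcal L(0,T)$. By Theorem \ref{t:main} and Fubini's theorem,
\[
\E\,\mathcal L(0,T)\le T\ell^p .
\]
This proves the bound on the number of linear systems. The accuracy of $y_{\rm out}$ is given by part i) of Lemma \ref{l:center}.
\end{proof}

\section{Identification of the optimal vertex}\label{s:exact}

It remains to show that the active and inactive constraints are separated at $\mu_{\rm out}$. As in the termination arguments of \cite{Y,ST}, we bound the positive optimal slacks and multipliers from below.

\begin{proof}[Proof of Theorem \ref{t:exact}]
All events in this proof are intersected with the event that $P_i\subset B_R$ for all $i$, which has overwhelming probability.

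Given $A$, the vectors $b$ and $c$ have densities. Almost surely, therefore, the constraints active at any point are linearly independent, and $c$ is not in the span of fewer than $d$ rows. Let $y^*$ be an optimum, with slacks $s_j^*$ and multipliers $x_j^*\ge0$, so that $c=\sum_jx_j^*a_j$ and $x_j^*s_j^*=0$. It follows that exactly $d$ constraints are active, that all of them have $x_j^*>0$, and that $y^*$ is unique.

Fix $i$ and put $\ve=n^{-3}$. Let $Y_i^*(v)$ be the maximizer of $v\cdot y$ over $P_i$. It is unique for almost every $v$, and it does not depend on $b_i$. If $s_i^*>0$, then $y^*=Y_i^*(c)$. Integrating over $b_i$, we get
\begin{equation}\label{eq:sstar}
\P(0<s_i^*<\ve)\le K\ve .
\end{equation}

Suppose next that $0<x_i^*<\ve$. Then $a_i\cdot y^*=b_i$, and $y^*$ maximizes $(c-x_i^*a_i)\cdot y$ over $P_i$. The value of $a_i\cdot y$ at a maximizer of $(c-\tau a_i)\cdot y$ is nonincreasing in $\tau$. Hence
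\[
a_i\cdot Y_i^*(c-\ve a_i)\le b_i\le a_i\cdot Y_i^*(c).
\]
When $P_i\subset B_R$, the expectation over $c$ of the length of this interval is at most
\[
R|a_i|\int|\psi(v)-\psi(v+\ve a_i)|\,dv\le\frac{R\ve|a_i|^2}{\sqrt d}.
\]
Consequently
\begin{equation}\label{eq:xstar}
\P(0<x_i^*<\ve)\le KR\,\ve\sqrt d .
\end{equation}
By \eqref{eq:sstar} and \eqref{eq:xstar}, outside an event of probability $Cn^{-3/2}$, every positive $s_j^*$ and every positive $x_j^*$ is at least $n^{-3}$.

Let $s_j=s_j(y(\mu_{\rm out}))$ and $x_j=\mu_{\rm out}/s_j$. By \eqref{eq:central}, $x-x^*$ lies in the kernel of $A^T$, while $s-s^*$ lies in the range of $A$. These vectors are orthogonal, which means that
\[
\sum_j(x_js_j^*+x_j^*s_j)=n\mu_{\rm out}.
\]
For an active constraint this gives $s_j\le n\mu_{\rm out}/x_j^*\le n^{-5}$. For an inactive constraint it gives $s_j\ge s_j^*/n\ge n^{-4}$. By Theorem \ref{t:follow}, outside a further event of probability $n^{-10}$, the $d$ smallest slacks of $y_{\rm out}$ belong exactly to the active constraints.
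\end{proof}

\appendix

\section{Concentration inequalities}

We use the general Hoeffding inequality and the Hanson--Wright inequality; see \cite[Proposition 2.5.2 and Theorems 2.6.3, 6.2.1]{V}.

\begin{proposition}\label{p:HW}
Let $a\in\R^d$ have independent centered coordinates $\alpha_k$ with $\E\,e^{\alpha_k^2/K^2}\le2$. There are $C,p_0>0$, depending only on $K$, such that for all $v\ne0$ and $t>0$
\begin{equation}\label{eq:hoef}
\E\,e^{a\cdot v}\le e^{C|v|^2},\qquad\P(|a\cdot v|\ge t|v|)\le2e^{-t^2/C}.
\end{equation}
If the coordinates have variance one and $M\ne0$ is positive semidefinite, then
\begin{equation}\label{eq:HW}
\P\big(|a^TMa-\Tr M|\ge t\big)\le2\exp\Big(-\frac1C\min\Big(\frac{t^2}{\Tr M^2},\frac t{\|M\|}\Big)\Big)
\end{equation}
and
\begin{equation}\label{eq:PZ}
\E\,(a^TMa)^2\le C(\Tr M)^2,\qquad\P\big(a^TMa\ge\tfrac12\Tr M\big)\ge p_0 .
\end{equation}
\end{proposition}

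The first bound in \eqref{eq:PZ} follows by integrating \eqref{eq:HW}. The second then follows from the Paley--Zygmund inequality. Both are trivial for $M=0$.

Half-spaces in $\R^d$ form a class of VC dimension $d+1$. The next statement combines the resulting bound on the empirical process \cite[Theorem 8.3.23]{V} with the bounded differences inequality \cite[Theorem 2.9.1]{V}.

\begin{proposition}\label{p:VC}
Let $X_1,\dots,X_k$ be independent and identically distributed in $\R^d$, and let $t>0$. With probability at least $1-e^{-2t^2/k}$, every half-space $\mathcal H$ satisfies
\[
\big|\{j:X_j\in\mathcal H\}\big|\ge k\,\P(X_1\in\mathcal H)-C\sqrt{dk}-t,
\]
where $C$ is an absolute constant.
\end{proposition}

\begin{thebibliography}{99}

\bibitem{ABGJ} X. Allamigeon, P. Benchimol, S. Gaubert, M. Joswig, Log-barrier interior point methods are not strongly polynomial. \emph{SIAM J. Appl. Algebra Geom.} 2 (2018).

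\bibitem{AJPY} K. M. Anstreicher, J. Ji, F. A. Potra, Y. Ye, Probabilistic analysis of an infeasible-interior-point algorithm for linear programming. \emph{Math. Oper. Res.} 24 (1999).

\bibitem{AMV} K. Axiotis, A. Madry, A. Vladu, Circulation control for faster minimum cost flow in unit-capacity graphs. \emph{Proc. FOCS} (2020).

\bibitem{AW} J.-M. Aza\"{\i}s, M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}. Wiley, 2009.

\bibitem{BOT} M. Bakhshi, J. Ostrowski, K. Tikhomirov, On the optimal objective value of random linear programs. Preprint (2024).

\bibitem{CMS} C. Cacciapuoti, A. Maltsev, B. Schlein, Bounds for the Stieltjes transform and the density of states of Wigner matrices. \emph{Probab. Theory Related Fields} 163 (2015).

\bibitem{DMS} J.-P. Dedieu, G. Malajovich, M. Shub, On the curvature of the central path of linear programming theory. \emph{Found. Comput. Math.} 5 (2005).

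\bibitem{DNT} A. Deza, E. Nematollahi, T. Terlaky, How good are interior point methods? Klee--Minty cubes tighten iteration-complexity bounds. \emph{Math. Program.} 113 (2008).

\bibitem{DST} J. Dunagan, D. A. Spielman, S.-H. Teng, Smoothed analysis of condition numbers and complexity implications for linear programming. \emph{Math. Program.} 126 (2011).

\bibitem{EK} N. El Karoui, D. Bean, P. J. Bickel, C. Lim, B. Yu, On robust regression with high-dimensional predictors. \emph{Proc. Natl. Acad. Sci. USA} 110 (2013).

\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau, Wegner estimate and level repulsion for Wigner random matrices. \emph{Int. Math. Res. Not.} (2010).

\bibitem{G} J. Gondzio, Interior point methods 25 years later. \emph{European J. Oper. Res.} 218 (2012).

\bibitem{HB} P. Huhn, K. H. Borgwardt, Interior-point methods: worst case and average case analysis of a phase-I algorithm and a termination procedure. \emph{J. Complexity} 18 (2002).

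\bibitem{KLS} T. Kathuria, Y. P. Liu, A. Sidford, Unit capacity maxflow in almost $O(m^{4/3})$ time. \emph{Proc. FOCS} (2020).

\bibitem{LS} Y. T. Lee, A. Sidford, Path finding methods for linear programming. \emph{Proc. FOCS} (2014).

\bibitem{MTY} S. Mizuno, M. J. Todd, Y. Ye, On adaptive-step primal-dual interior-point algorithms for linear programming. \emph{Math. Oper. Res.} 18 (1993).

\bibitem{R} J. Renegar, A polynomial-time algorithm, based on Newton's method, for linear programming. \emph{Math. Program.} 40 (1988).

\bibitem{SSZ} G. Sonnevend, J. Stoer, G. Zhao, On the complexity of following the central path of linear programs by linear extrapolation II. \emph{Math. Program.} 52 (1991).

\bibitem{ST} D. A. Spielman, S.-H. Teng, Smoothed analysis of termination of linear programming algorithms. \emph{Math. Program.} 97 (2003).

\bibitem{T} M. J. Todd, Probabilistic models for linear programming. \emph{Math. Oper. Res.} 16 (1991).

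\bibitem{V} R. Vershynin, \emph{High-Dimensional Probability}. Cambridge University Press, 2018.

\bibitem{Y} Y. Ye, Toward probabilistic analysis of interior-point algorithms for linear programming. \emph{Math. Oper. Res.} 19 (1994).

\end{thebibliography}

\end{document}
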